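\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcounter{paraga}[section]
\renewcommand{\theparaga}{{\bf\arabic{paraga}.}}
\newcommand{\paraga}{\medskip \addtocounter{paraga}{1}\noindent{\theparaga\ } }

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}

\begin{document}

\title{\LARGE{\textbf{The optimal time exponent for finitely differentiable quasi-convex Hamiltonians}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider perturbations of size $\eps$, in the $C^k$ topology, of a quasi-convex integrable Hamiltonian with $n\geq3$ degrees of freedom. For $k\geq n+3$ and $0<b\leq\frac1{2(n-1)}$, we prove that the actions vary by $O(\eps^b)$ during a time of order $\eps^{-a}$, with $a=\frac12+\frac{(k-1)(1-2b)}{2(n-2)}$. For $k$ large in terms of $n$, we construct orbits which drift by a distance of order one in time $\eps^{-\frac12-\frac{k-1}{2(n-2)}}$, up to a power of $|\log\eps|$. The optimal time exponent is therefore $\frac12+\frac{k-1}{2(n-2)}$.
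\end{abstract}

\section{Introduction}

This paper is about the time needed for the action variables to move in a Hamiltonian system
\[ H(\theta,I)=h(I)+f(\theta,I),\qquad (\theta,I)\in\T^n\times\R^n, \]
where $h$ is quasi-convex and $f$ has a small size $\eps$.

\paraga For analytic systems, Nekhoroshev's theorem (\cite{Nek77}) confines the actions to a distance $O(\eps^b)$ during a time $\exp(c\eps^{-a})$. Under quasi-convexity one can take $a=b=1/(2n)$ (\cite{Loc92}, \cite{LN92}, \cite{Pos93}). Bounemoura and Marco (\cite{BM11}) observed that a drifting orbit must cross simple resonances, and deduced that $a$ can approach $1/(2(n-1))$ as $b\to0$. Using double resonances, J.~Zhang and K.~Zhang (\cite{ZZ17}) approached $1/(2(n-2))$, the exponent of the examples in \cite{Bes96}, \cite{Bes97} and \cite{Zha11}. Recently Yu and Li (\cite{YL26}) proved that the optimal exponent for $b=1/(2n)$ is $(n-1)/(2n(n-2))$.

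\paraga When $f$ is small only in the $C^k$ topology, the estimates take the form
\begin{equation}\label{nek}
|I(t)-I(0)|\leq c_1\eps^b,\qquad |t|\leq c_2\eps^{-a}.
\end{equation}
Bounemoura (\cite{Bou10}) proved (\ref{nek}) with $a=(k-2)/(2n)$ and $b=1/(2n)$. He noted that the argument of \cite{BM11} brings $a$ close to $(k-2)/(2(n-1))$, and left open the question of the optimal exponents. Barbieri, Marco and Massetti (\cite{BMM22}) treated H\"older perturbations of steep analytic Hamiltonians, for $k\geq n+1$. In the convex case they obtain $a=\frac12+\frac{k-1}{2n}$ and $b=1/(2n)$, up to a logarithmic loss in the time. Polynomially fast instability is known to occur (see \cite{MS04}, \cite{KL08}), but to our knowledge no example has matched a stability estimate in this setting.

\paraga We prove (\ref{nek}), for $k\geq n+3$, with
\begin{equation}\label{ab}
a=a(b):=\frac12+\frac{(k-1)(1-2b)}{2(n-2)},\qquad 0<b\leq\frac1{2(n-1)},
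\end{equation}
and we show that for $k$ large the limit $a(0)$ cannot be exceeded. For three degrees of freedom and $k\geq11$, for instance, the shortest time for a drift of order one is $\eps^{-k/2}$ up to logarithms. The exponents quoted above grow like $k/6$ or $k/4$ in this case.

\paraga The stability proof uses Lochak's periodic averaging, as implemented in \cite{MS02} and \cite{Bou10}. The plan of forcing a double resonance comes from \cite{BM11} and \cite{ZZ17}. The closest argument is the analytic one of \cite{YL26}, where successive averagings with growing cut-offs and shrinking radii produce two small divisors, and where inequality (\ref{sign}) below also appears. In finite differentiability the relevant resonances have polynomial rather than logarithmic order. One has to show that the loss due to their order is paid for by the decrease of the perturbation, and no derivative may be lost on the way.

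The examples follow Arnold's mechanism (\cite{Arn64}). As in the constructions of Herman, Marco and Sauzin (\cite{MS02}, \cite{MS04}), a pendulum acts on rotators through bump functions, arranged so that the orbit can be computed exactly. To reach the optimal exponent we adapt the width of the bumps to the distance from double resonances, and we follow a path in action space which avoids all the other slow regions.

\section{Main results}

\paraga Let $\T^n=\R^n/\Z^n$ and $\mathcal D_R=\T^n\times B_R$, where $B_R$ is the open ball of radius $R$ about the origin for the supremum norm. Everywhere else $|\cdot|$ is the Euclidean norm and $B(I,r)$ is a Euclidean ball. The $C^k$ norm of a function is the largest supremum of its partial derivatives of order at most $k$. Our hypotheses are those of \cite{Bou10}: for an integer $k\geq3$,
\begin{equation}\label{H}\tag{$\ast$}
H=h+f,\qquad |f|_{C^k(\mathcal D_R)}<\eps,
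\end{equation}
\begin{equation}\label{B}\tag{B}
|h|_{C^k(B_R)}<M,
\end{equation}
and, for some $m>0$ and all $I\in B_R$, $u\in\R^n$,
\begin{equation}\label{C}\tag{C}
\nabla h(I)\cdot u=0\ \Longrightarrow\ \nabla^2h(I)u\cdot u\geq m|u|^2.
\end{equation}

\paraga The stability result is the following.

\begin{theorem}\label{stab}
Let $n\geq3$ and $k\geq n+3$, and assume (\ref{H}), (\ref{B}) and (\ref{C}). There are $c_1,c_2,\rho_0>0$ such that, if $c_1\eps^{\frac1{2(n-1)}}\leq\rho\leq\rho_0$, every solution with $I(0)\in B_{R/2}$ satisfies
\[ |I(t)-I(0)|\leq\rho,\qquad |t|\leq \frac{c_2}{\sqrt\eps}\left(\frac{\rho}{\sqrt\eps}\right)^{\frac{k-1}{n-2}}. \]
In particular (\ref{nek}) holds with the exponents (\ref{ab}) for small $\eps$.
\end{theorem}

At the classical radius $b=1/(2n)$ this gives $a=\frac12+\frac{(k-1)(n-1)}{2n(n-2)}$. In the opposite direction, set $k_n=8(n-2)^3+2(n-2)+1$.

\begin{theorem}\label{inst}
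Let $n\geq3$, $R=4$ and $h(I)=\frac12(I_1^2+\dots+I_{n-1}^2)+I_n$. There is $C=C(n,k)$ such that the following holds for all small $\eps$.

(i) If $k\geq k_n$, there are $f\in C^\infty$ with $|f|_{C^k(\mathcal D_R)}<\eps$ and a solution with $I(0)\in B_{R/2}$ such that
\[ |I(t)-I(0)|\geq\tfrac12\quad\text{for some}\quad 0<t\leq|\log\eps|^C\,\eps^{-\frac12-\frac{k-1}{2(n-2)}}. \]

(ii) If $k\geq3$ and $\eps^{\frac1{2(n-1)}}\leq\rho\leq\frac13$, there are such a perturbation and such a solution with
\[ |I(t)-I(0)|>\rho\quad\text{for some}\quad 0<t\leq|\log\eps|^C\,\frac{\rho}{\eps^{3/2}}\left(\frac{\rho}{\sqrt\eps}\right)^{\frac{k-1}{n-2}}. \]
\end{theorem}

Let $a^*(b)$ be the supremum of those $a$ for which (\ref{nek}) holds for every $h$ satisfying (\ref{B}) and (\ref{C}), with constants depending on $h$. The two theorems give at once:

\begin{corollary}
If $n\geq3$ and $k\geq k_n$, then
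\[ \sup_{b>0}a^*(b)=\frac12+\frac{k-1}{2(n-2)}. \]
If $k\geq n+3$ and $0<b\leq\frac1{2(n-1)}$, then $a(b)\leq a^*(b)\leq a(b)+1-b$.
\end{corollary}

\paraga For low regularity we add a simpler estimate.

\begin{theorem}\label{speed}
Let $n\geq2$ and $k\geq3$. Assume (\ref{H}), (\ref{B}), (\ref{C}) and that $\nabla h$ does not vanish. There are $c,\rho_0>0$ such that every solution with $I(0)\in B_{R/2}$ satisfies
\[ |I(t)-I(0)|\leq c\left(\eps^{\frac1{2n}}+|t|\,\eps^{1+\frac{k-1}{2n}}\right) \]
as long as the right-hand side is at most $\rho_0$.
\end{theorem}

This gives (\ref{nek}) with $b=1/(2n)$ and $a=1+\frac{k-2}{2n}$, a time longer than that of \cite{Bou10} by a factor $\eps^{-1}$. It also shows that Theorem~\ref{inst}(i) is false for $k<1+n(n-2)/2$, so some lower bound on $k$ is needed there. We do not claim that $k_n$ is the best one. For a fixed $b>0$ we do not determine $a^*(b)$ exactly: we locate it in an interval of length less than one, whatever the value of $k\geq n+3$.

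\paraga Constants depend only on $n,k,R$ and $h$. We write $X\lesssim Y$ for $X\leq CY$ with such a constant, and $X\asymp Y$ if also $Y\lesssim X$. Section~\ref{s3} contains two normal form statements. Theorems~\ref{stab} and~\ref{speed} are proved in Section~\ref{s4}, and Theorem~\ref{inst} in Section~\ref{s5}.

\section{Analytical part}\label{s3}

\subsection{Elementary estimates}

\paraga For a function $g$ on $\T^n\times U$, $r>0$ and $N\geq1$, put
\[ |g|_{j,r,N}=\max_{|\alpha|+|\beta|\leq j}N^{-|\alpha|}r^{|\beta|}\sup|\partial_\theta^\alpha\partial_I^\beta g|. \]
This is the $C^j$ norm in the rescaled variables $(N\theta,I/r)$. We write $|g|_j$ when $r$ and $N$ are clear. With $\{g,\chi\}=\partial_\theta g\cdot\partial_I\chi-\partial_Ig\cdot\partial_\theta\chi$,
\[ |\{g,\chi\}|_{j-1}\lesssim Nr^{-1}|g|_j|\chi|_j. \]
If $j\geq1$ and $\delta=Nr^{-1}|\chi|_{j+1}$ is small, the flow $\Phi^\chi_t$, $|t|\leq1$, is $O(\delta)$-close to the identity in the rescaled $C^j$ norm. It moves the actions by $O(\delta r)$, is defined wherever this leaves room in $U$, and $|g\circ\Phi_t^\chi|_j\lesssim|g|_j$ (see \cite[Section 3.1]{Bou10}).

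We also need a smoothing operator. Take a kernel $\psi_1(\theta)\psi_2(I)$ such that $\hat\psi_1$ is smooth, supported in the unit ball and equal to $1$ near $0$, while $\psi_2$ is smooth, supported in the unit ball, with integral $1$ and vanishing moments of orders $1,\dots,k$. Let $S_\varrho$ be the convolution with this kernel at scale $\varrho\leq1$ in the rescaled variables. Then $S_\varrho g$ has only harmonics $|\nu|\leq N/\varrho$. At distance more than $\varrho r$ from $\partial U$, Taylor's formula gives
\begin{equation}\label{smooth}
|g-S_\varrho g|_j\lesssim\varrho^{k-j}|g|_k\quad(j\leq k),\qquad |S_\varrho g|_j\lesssim\varrho^{k-j}|g|_k\quad(k\leq j\leq k+2).
\end{equation}

\paraga We call $h$ \emph{$\lambda$-quasi-convex} if
\[ |\nabla h(I)\cdot u|\leq\lambda|u|\ \Longrightarrow\ \nabla^2h(I)u\cdot u\geq\lambda|u|^2. \]
By (\ref{C}) and compactness, our Hamiltonian $h$ is $2\lambda$-quasi-convex on $B_{3R/4}$ for some $\lambda\in(0,1]$, which we fix. Any function whose gradient and Hessian are within $\lambda$ of those of $h$ is then $\lambda$-quasi-convex. We also fix a constant $M_1\geq1$, large compared with $M$.

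\begin{lemma}\label{conv}
Let $h$ be $\lambda$-quasi-convex with $|\nabla^2h|\leq M_1$ on the segment $[I,I+u]$. If $|u|\leq\lambda/(M_1+1)$ and $|h(I+u)-h(I)|\leq|u|^2$, then
\[ h(I+u)-h(I)-\nabla h(I)\cdot u\geq\lambda|u|^2/2. \]
\end{lemma}

\begin{proof}
By the mean value theorem, $\phi(s)=h(I+su)$ satisfies $|\phi'|\leq(1+M_1)|u|^2\leq\lambda|u|$ on $[0,1]$. Hence $\phi''\geq\lambda|u|^2$.
\end{proof}

\subsection{The periodic case}

\begin{proposition}\label{per}
There are $A\geq3$ and $c_0>0$, depending only on $n,k,\lambda,M_1$, with the following property. Let $r\leq c_0$, $N\geq1$, and let $H=h+f$ be of class $C^k$ on $\T^n\times B(I_0,Ar)$. Assume that $h$ is $\lambda$-quasi-convex and
\[ |D^ih|\leq M_1r^{2-i}\quad(2\leq i\leq k),\qquad |f|_{k,r,N}\leq\eta\leq c_0r^2. \]
If $T>0$, $T\omega\in\Z^n$ and $|\nabla h(I_0)-\omega|\leq r$, then every solution with $I(0)=I_0$ stays in $\T^n\times B(I_0,Ar)$ for
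\[ |t|\leq c_0\,\frac{r}{N\eta}\,(TrN)^{1-k}. \]
\end{proposition}

\begin{proof}
Put $A=3+4/\lambda$ and $\delta=TrN$. If $\delta\geq1$ the claim follows from $|\dot I|\lesssim N\eta$, so assume $\delta<1$. Write $h=l+h_*$ with $l(I)=h(I_0)+\omega\cdot(I-I_0)$. Then $|h_*|_k\lesssim r^2$.

For $0\leq i\leq k-1$ we bring $H$ to the form $l+g_i+f_i$, with
\[ \{g_i,l\}=0,\qquad |g_i-h_*|_{k-i}\lesssim\eta,\qquad |f_i|_{k-i}\lesssim\eta\delta^i. \]
Start with $g_0=h_*$ and $f_0=f$. Given $i\leq k-2$, set
\[ [f_i]=\frac1T\int_0^Tf_i\circ\Phi^l_t\,dt,\qquad \chi=\frac1T\int_0^Tt\,(f_i-[f_i])\circ\Phi^l_t\,dt. \]
Then $\{\chi,l\}=f_i-[f_i]$. Since $\Phi_t^l$ is a translation, $|\chi|_{k-i}\lesssim T\eta\delta^i$, so $Nr^{-1}|\chi|_{k-i}\lesssim\delta\eta/r^2$ is small. Composing with $\Phi_1^\chi$ gives $g_{i+1}=g_i+[f_i]$ and
\[ f_{i+1}=\int_0^1\{g_i+tf_i+(1-t)[f_i],\chi\}\circ\Phi_t^\chi\,dt. \]
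Hence $|f_{i+1}|_{k-i-1}\lesssim Nr^{-1}\cdot r^2\cdot T\eta\delta^i=\eta\delta^{i+1}$.

The resulting transformation $\Phi$ is symplectic and of class $C^1$. It moves the actions by $O(\eta/r)$, so for small $c_0$ it is defined over $B(I_0,(A-1)r)$ and its image covers $|I-I_0|\leq(A-2)r$. As long as a solution stays in the latter set, its preimage solves the equations of $H\circ\Phi$. Along this preimage,
\[ \left|\frac d{dt}g_{k-1}\right|=|\{g_{k-1},f_{k-1}\}|\lesssim Nr\eta\delta^{k-1}. \]
Moreover $g_{k-1}\circ\Phi^{-1}=h_*+O(\eta)$ and $h_*(I_0)=0$. For small $c_0$ we obtain $|h_*(I(t))|\leq r^2$ on the time interval of the statement.

Let $u=I(t)-I_0$ and suppose $|u|\geq r$. Conservation of energy gives $|h(I(t))-h(I_0)|\leq2\eta\leq|u|^2$. By Lemma~\ref{conv},
\[ \lambda|u|^2/2\leq h_*(I(t))+r|u|\leq2r|u|. \]
Thus $|u|\leq(A-3)r$, and the solution never reaches $|u|=(A-2)r$.
\end{proof}

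\subsection{Normal form away from resonances}

Assume now $k\geq6$, and put
\[ \sigma=\frac k2-\frac1k,\qquad \gamma=k-\frac1k. \]
The next statement makes the perturbation smaller, at the price of finer scales but without any loss of derivatives.

\begin{proposition}\label{nonres}
For every large $\Lambda$ there are $C_\Lambda,\kappa_\Lambda>0$ with the following property. Let $H=h+f$ on $\T^n\times U$, with
\[ |D^ih|\leq M_1s^{2-i}\quad(2\leq i\leq k+2),\qquad |f|_{k,s,N}\leq\eta=\kappa s^2,\qquad\kappa\leq\kappa_\Lambda. \]
Put $N'=\Lambda N$, $s'=\Lambda^{-\sigma}s$ and $\alpha=2M_1sN'$. Let $E$ be a set whose $2s$-neighbourhood lies in $U$, and assume
\[ |\nu\cdot\nabla h(I)|\geq\alpha\qquad(I\in E,\ \nu\in\Z^n,\ 0<|\nu|\leq N'). \]
Then there is a symplectic embedding $\Phi$, defined over the $s/2$-neighbourhood of $E$, which moves the actions by at most $s'$ and whose image contains $\T^n\times E$, such that $H\circ\Phi=h'(I)+f'(\theta,I)$ with
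\[ |f'|_{k,s',N'}\leq\Lambda^{-\gamma}\eta,\qquad |D^i(h'-h)|\leq C_\Lambda\kappa s^{2-i}\quad(0\leq i\leq k+2). \]
\end{proposition}

\begin{proof}
We work over the $s$-neighbourhood of $E$, where $\omega=\nabla h$ satisfies $|\nu\cdot\omega|\geq\alpha/2$ for $0<|\nu|\leq N'$. Let $f^\flat=S_{1/\Lambda}f$, for the scales $(s,N)$. Since $s'\leq s/\Lambda$, (\ref{smooth}) gives
\[ |f-f^\flat|_{k,s',N'}\leq C\Lambda^{-k}\eta,\qquad|f^\flat|_{k+2,s,N}\leq C\Lambda^2\eta, \]
with $C$ independent of $\Lambda$. Write $f^\flat=\bar f(I)+g$, where $g$ has zero average in $\theta$, and set $h'=h+\bar f$. This function satisfies the required bounds.

Fix a real Schwartz function $\psi$ on $\R$ with $\hat\psi(0)=1$ and $\hat\psi(\xi)=0$ for $|\xi|\geq1/2$. Define
\[ \chi(\theta,I)=-\int_\R\psi(\tau)\int_0^{\tau/\alpha}g(\theta+t\omega(I),I)\,dt\,d\tau. \]
Then
\[ \omega\cdot\partial_\theta\chi=g-\int_\R\psi(\tau)\,g(\theta+\tau\omega/\alpha,I)\,d\tau=g, \]
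because the last integral multiplies the harmonic $\nu$ by $\hat\psi(-\nu\cdot\omega/\alpha)=0$. In the variable $I/s$, the derivatives of $N't\omega(I)$ of orders $1,\dots,k+1$ are bounded by $N'|t|M_1s\leq|\tau|$. Hence $|\chi|_{k+1,s,N'}\leq C_\Lambda\eta/\alpha$, and
\[ (N'/s')\,|\chi|_{k+1,s',N'}\leq C_\Lambda\kappa. \]
For small $\kappa_\Lambda$, the map $\Phi=\Phi_1^\chi$ has the stated geometric properties, and
\[ f'=(f-f^\flat)\circ\Phi+\int_0^1\{\bar f+tg,\chi\}\circ\Phi^\chi_t\,dt. \]
Therefore $|f'|_{k,s',N'}\leq(C\Lambda^{-k}+C_\Lambda\kappa)\eta$, again with $C$ independent of $\Lambda$. This is at most $\Lambda^{-\gamma}\eta$ if $\Lambda$ is large and then $\kappa_\Lambda$ is small.
\end{proof}

\section{Proof of Theorems~\ref{stab} and~\ref{speed}}\label{s4}

\paraga The arithmetic input is a form of Dirichlet's theorem near a double resonance.

\begin{lemma}\label{dir}
Let $\nu_1,\nu_2\in\Z^n$ be independent, with $|\nu_i|\leq L_i$ and $|\nu_i\cdot\omega|\leq wL_i$. Let $K\geq4$ satisfy $K^{n-2}wL_1L_2\leq|\omega|$. Then there are $T,\mu>0$ and $\omega_*\in T^{-1}\Z^n$ with
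\[ |\omega-\omega_*|\leq\mu,\qquad w\leq\mu\lesssim|\omega|/K,\qquad T\mu\lesssim1/K. \]
\end{lemma}

\begin{proof}
Let $V=|\nu_1\wedge\nu_2|\in[1,L_1L_2]$, and let $\omega'$ be the projection of $\omega$ on $F=\{\nu_1,\nu_2\}^\perp$. Then
\[ \max(|\omega-\omega'|,w)\leq2wL_1L_2/V\leq2|\omega|K^{2-n}/V\leq|\omega|/2. \]
The lattice $F\cap\Z^n$ has rank $n-2$ and covolume at most $V$. Apply Minkowski's theorem to the cylinder in $F$ with axis $\omega'$, radius $1/K$ and length $CVK^{n-3}$. It gives $z\in\Z^n\setminus\{0\}$ and $T>0$ with $|z-T\omega'|\leq1/K$ and $1/2\leq T|\omega|\lesssim VK^{n-3}$. So $T|\omega-\omega'|$ and $Tw$ are $O(1/K)$. Take $\omega_*=z/T$ and $\mu=C'/(TK)$ with $C'$ large.
\end{proof}

\paraga We now follow a drifting orbit through a sequence of normal forms, on shorter and shorter time intervals, until it meets a double resonance.

\begin{proof}[Proof of Theorem~\ref{stab}]
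It is enough to consider positive times. Let $t_1$ be the first time at which $|I(t_1)-I(0)|=\rho$, and put $K_\rho=(\rho/\sqrt\eps)^{1/(n-2)}$. We must show that
\begin{equation}\label{goal}
t_1\gtrsim\eps^{-1/2}K_\rho^{k-1}.
\end{equation}
We take $\rho_0$ small and $c_1$ large. Then $\eps$ is small, $\rho/\sqrt\eps$ is large, and $K_\rho\geq c_1/\rho$.

\medskip

{\it First step: two resonances are crossed.} Let $t,t'\in[0,t_1]$ and $u=I(t')-I(t)$, with $|u|\geq\rho/2$. Conservation of energy and Lemma~\ref{conv} give
\begin{equation}\label{sign}
\nabla h(I(t))\cdot u\leq2\eps-\lambda|u|^2/2\leq-\lambda|u|^2/4.
\end{equation}
For each $t$, one of the choices $t'=0$, $t'=t_1$ is allowed, so $|\nabla h(I(t))|\geq\lambda\rho/8$. As $\nabla h(I(t))$ varies by $O(\rho)$, we get $|\nabla h(I(t))|\asymp\Omega$ on $[0,t_1]$, where $\Omega=|\nabla h(I(0))|$ and $\rho\lesssim\Omega\lesssim1$.

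Let $p=\lceil C\Omega/\rho\rceil$ with $C$ large. Choose two independent integer vectors within distance $n$ of $p(I(t_1)-I(0))/\rho$. By (\ref{sign}), each of them satisfies
\begin{equation}\label{init}
|\nu|\leq2p,\qquad\nu\cdot\nabla h(I(0))\leq-p\lambda\rho/8,\qquad\nu\cdot\nabla h(I(t_1))\geq p\lambda\rho/8.
\end{equation}

\medskip

{\it Second step: the induction.} Fix $\Lambda$ large, then $\kappa_0$ small, and put
\[ N_j=\Lambda^j,\quad \eta_j=2\eps\Lambda^{-\gamma j},\quad s_j=\sqrt{2\eps/\kappa_0}\,\Lambda^{-\sigma j},\quad\alpha_j=2M_1s_jN_{j+1}. \]
Then $\kappa_j=\eta_j/s_j^2=\kappa_0\Lambda^{-j/k}$, and we may assume $\kappa_0\leq\min(c_0,\kappa_\Lambda)$ and $C_\Lambda\sum_j\kappa_j\leq\lambda/16$.

We construct compact intervals $[0,t_1]=\mathcal J_0\supset\mathcal J_1\supset\cdots$, Hamiltonians $H_j=h_j+f_j$, and solutions $(\theta_j,I_j)$ of $H_j$ on $\mathcal J_j$. Writing $\omega_j(t)=\nabla h_j(I_j(t))$, they have the following properties.

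\begin{itemize}
\item[(a)] $H_j$ is defined over the $As_j$-neighbourhood of $I_j(\mathcal J_j)$. There $h_j$ is $\lambda$-quasi-convex, $|D^ih_j|\leq M_1s_j^{2-i}$ for $2\leq i\leq k+2$, and $|f_j|_{k,s_j,N_j}\leq\eta_j$.
\item[(b)] For $j\geq1$, $H_j=H_{j-1}\circ\Phi_j$. The symplectic map $\Phi_j$ moves the actions by at most $s_j$ and sends $(\theta_j,I_j)$ to $(\theta_{j-1},I_{j-1})$. Moreover $|\omega_j-\omega_{j-1}|\leq s_{j-1}/8$ on $\mathcal J_j$.
\item[(c)] There are two independent integer vectors of norm at most $pN_{j+1}$ such that, for each of them, $\nu\cdot\omega_j$ takes on $\mathcal J_j$ a value $\geq p\alpha_j$ and a value $\leq-p\alpha_j$.
\end{itemize}

For $j=0$ we keep $H_0=H$ and the given solution. We let $h_0=S_{s_0}h$ (with $r=N=1$) and $f_0=f+h-h_0$. By (\ref{smooth}), $|D^i(h-h_0)|\lesssim s_0^{k-i}$ for $i\leq k$, and $s_0^k=o(\eps)$. This gives (a), with $M_1-1$ in place of $M_1$, and $|\omega_0-\nabla h(I)|\leq s_0/8$. Property (c) follows from (\ref{init}), since $s_0/\rho$ is small.

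Suppose level $j$ is constructed. We \emph{stop} if there are $t_*\in\mathcal J_j$ and independent $\nu_1,\nu_2\in\Z^n$ with
\begin{equation}\label{stop}
|\nu_1|\leq N_{j+1},\quad|\nu_2|\leq pN_{j+1},\quad|\nu_1\cdot\omega_j(t_*)|\leq10\alpha_j,\quad|\nu_2\cdot\omega_j(t_*)|\leq10p\alpha_j.
\end{equation}
Assume that we do not stop. We claim that there is an interval $\mathcal J_{j+1}\subset\mathcal J_j$ on which
\begin{equation}\label{nr}
|\nu\cdot\omega_j|\geq\alpha_j\qquad(0<|\nu|\leq N_{j+1}),
\end{equation}
and on which the sign changes in (c) occur for two independent vectors of norm at most $3pN_{j+1}$.

If (\ref{nr}) holds on all of $\mathcal J_j$, take $\mathcal J_{j+1}=\mathcal J_j$. Otherwise consider the quadruples $(t,t',\nu_1,\nu_2)$, with $t,t'\in\mathcal J_j$ and $\nu_1,\nu_2$ independent, such that
\[ |\nu_1|\leq N_{j+1},\quad|\nu_2|\leq pN_{j+1},\quad|\nu_1\cdot\omega_j(t)|\leq\alpha_j,\quad|\nu_2\cdot\omega_j(t')|\leq p\alpha_j. \]
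Such quadruples exist: a vector violating (\ref{nr}) is independent of one of the two vectors in (c), and these are exactly resonant at some time. Choose one with $|t-t'|$ minimal. We have $t\neq t'$ because (\ref{stop}) fails. Let $\mathcal J_{j+1}$ be the interval between $t$ and $t'$.

A vector violating (\ref{nr}) at an interior time would be independent of $\nu_1$ or of $\nu_2$, and would give a quadruple with closer times. So (\ref{nr}) holds on $\mathcal J_{j+1}$. Since (\ref{stop}) fails, we can choose the signs of $\nu_1,\nu_2$ so that
\[ \nu_2\cdot\omega_j(t)>10p\alpha_j,\qquad\nu_1\cdot\omega_j(t')>10\alpha_j. \]
For both $\nu=\nu_2-p\nu_1$ and $\nu=\nu_2-2p\nu_1$ we then have $\nu\cdot\omega_j(t)\geq8p\alpha_j$ and $\nu\cdot\omega_j(t')\leq-9p\alpha_j$. The claim is proved.

Apply Proposition~\ref{nonres} with $E=I_j(\mathcal J_{j+1})$. For large $\Lambda$ we have $(A+1)s_{j+1}\leq s_j/2$ and $M_1s_{j+1}+C_\Lambda\kappa_js_j\leq s_j/8$. Together with the bound on $\sum\kappa_j$, this gives (a) and (b) at level $j+1$. For the two vectors of the claim, replacing $\omega_j$ by $\omega_{j+1}$ changes $\nu\cdot\omega_j$ by at most $3pN_{j+1}s_j/8\leq p\alpha_j/2$. Since $\alpha_{j+1}\leq\alpha_j/2$ and $3N_{j+1}\leq N_{j+2}$, (c) holds as well.

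The process must stop. Indeed (c) shows that $\omega_j$ varies by at least $s_j$, while $|\dot\omega_j|\lesssim N_j\eta_j$. So $t_1\gtrsim s_j/(N_j\eta_j)$, and this tends to infinity with $j$.

\medskip

{\it Third step: confinement.} Suppose that (\ref{stop}) holds at level $j$. By (b),
\[ |\omega_j(t_*)-\omega_i(t_*)|\leq s_i/4\quad(i\leq j),\qquad|\omega_j(t_*)-\nabla h(I(t_*))|\leq s_0/2. \]
In particular $|\omega_j(t_*)|\asymp\Omega$. Apply Lemma~\ref{dir} to $\omega_j(t_*)$, with $L_1=N_{j+1}$, $L_2=pN_{j+1}$, $w=20M_1s_j$ and the largest admissible $K$. Since $p\asymp\Omega/\rho$ and $\sigma>2$,
\[ K\asymp\left(\frac{\rho}{s_jN_j^2}\right)^{\frac1{n-2}}\asymp K_\rho\,\Lambda^{j\frac{\sigma-2}{n-2}}\gtrsim\frac{c_1}{\rho}. \]
We obtain $T,\omega_*$ and $\mu$, with $s_j<\mu\lesssim\rho/c_1$ and $T\mu\lesssim1/K$.

If $2\mu>s_0$, apply Proposition~\ref{per} to the original Hamiltonian at $I(t_*)$, with $r=2\mu$, $N=1$ and $\eta=\eps$. The action stays within $2A\mu<\rho/2$ of $I(t_*)$, in the past and in the future, during a time $\gtrsim\mu\eps^{-1}K^{k-1}\gtrsim\eps^{-1/2}K_\rho^{k-1}$.

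If $2\mu\leq s_0$, let $i$ be the largest index with $s_i\geq2\mu$. Then $i<j$, $s_i\lesssim\mu$ and $|\omega_i(t_*)-\omega_*|\leq s_i$. Apply Proposition~\ref{per} to $H_i$ at $I_i(t_*)$, with $r=s_i$, $N=N_i$ and $\eta=\eta_i$. The confined solution is sent by $\Phi_1\circ\dots\circ\Phi_i$ to the given solution of $H$. So $|I(t)-I(t_*)|\lesssim s_0$, which is less than $\rho/2$, during a time at least of order
\[ \frac{s_i}{N_i\eta_i}\left(\frac K{N_i}\right)^{k-1}\asymp\eps^{-1/2}K_\rho^{k-1}\Lambda^{e},\qquad e=-\frac k2\,i+\frac{(\sigma-2)(k-1)}{n-2}\,j. \]
Now $(\sigma-2)(k-1)>k(k-5)/2\geq k(n-2)/2$, so $e\geq0$.

One of $I(0)$ and $I(t_1)$ is at distance at least $\rho/2$ from $I(t_*)$. In both cases this proves (\ref{goal}).
\end{proof}

\paraga The other stability theorem uses only Proposition~\ref{per}.

\begin{proof}[Proof of Theorem~\ref{speed}]
On $B_{3R/4}$ we have $|\nabla h|\asymp1$. Let $K=c'\eps^{-1/(2n)}$ with $c'$ small. At any point $I_0$ of the orbit, Dirichlet's theorem gives $T$ with $1\lesssim T\lesssim K^{n-1}$ and $\omega\in T^{-1}\Z^n$ with $|\nabla h(I_0)-\omega|\leq r:=1/(TK)$. Then $\eps\leq c_0r^2$ and $r\lesssim1/K$. By Proposition~\ref{per}, the action moves by at most $Ar$ during the time $c_0r\eps^{-1}K^{k-1}$. Repeat this from the end of that time interval. The complete intervals in $[0,t]$ contribute at most $Ac_0^{-1}|t|\eps K^{1-k}$ to the displacement, and the last one contributes $O(1/K)$.
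\end{proof}

\section{Proof of Theorem~\ref{inst}}\label{s5}

\paraga The notation of this section is independent of the previous two. Put $d=n-2$. We denote the first angle and action by $(x,y)$, the next $d$ by $(\varphi,J)$, and we use $\theta_n$ as time. Set
\[ v=\sqrt\eps\,|\log\eps|^{-k},\qquad L=|\log v|. \]
We write $X\lessapprox Y$ for $X\leq L^CY$. All the actions $J$ below lie in a fixed bounded set, and $\|\cdot\|$ is the distance to the integer lattice.

The pair $(x,y)$ will be a pendulum with speed $v$. It waits near a saddle until $\varphi$ has a suitable value, and then passes through bumps of width $1/K$, each of which changes $J$ by $v^2K^{1-k}$. Wide bumps are much stronger, but they can be used only if the trajectory does not return close to itself during the passage. Accordingly, we call $J$ \emph{$K$-separated} if
\[ \|qJ\|\geq1/K\qquad\text{for all integers }1\leq q\leq1/(Kv). \]
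For $\nu=(\nu_0,\nu')\in\Z\times\Z^d$ we put
\[ \nu(J)=\nu_0+\nu'\cdot J,\qquad g_J(\nu)=|\nu|+|\nu(J)|/v,\qquad g(J)=\min_{\nu\neq0}g_J(\nu)\geq1. \]

\paraga We use the following facts from the geometry of numbers (\cite{Cas59}, and \cite{BHW93} for the second). Consider a lattice and a norm in dimension $D$, with successive minima $\ell_1\leq\dots\leq\ell_D$. With constants depending only on $D$:
\begin{itemize}
\item[(G1)] $\ell_1\cdots\ell_D$ is comparable to the covolume divided by the volume of the unit ball;
\item[(G2)] the number of lattice points of norm at most $t$ is $\lesssim\prod_i(1+t/\ell_i)$;
\item[(G3)] $\ell_D\ell_1^*\lesssim1$, where $\ell_1^*$ is the first minimum of the dual lattice for the dual norm, and every point is within $D\ell_D$ of the lattice.
\end{itemize}
We also fix a badly approximable $\zeta\in\R^{d-1}$ with $|\zeta|\leq1$ (\cite{Sch80}). Thus
\begin{equation}\label{bad}
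\|q\zeta\|\gtrsim q^{-\frac1{d-1}}\quad(q\geq1),\qquad|\nu\cdot(1,\zeta)|\gtrsim|\nu|^{1-d}\quad(\nu\in\Z^d\setminus\{0\}).
\end{equation}
For $d=1$ there is no $\zeta$: the first condition is dropped and the second is trivial.

\subsection{A path in action space}

Define
\[ K_0=v^{-\frac{4d}{4d^2+1}},\qquad K_i=2^iK_0,\qquad G_i=\frac{L^3}{vK_i^d},\qquad\Delta=\left(\frac{L^4}{K_0}\right)^d. \]
Then $G_0=L^3K_0^{1/(4d)}$ and $vG_0\leq\Delta/L$. Let $i_*$ be the first index with $G_{i_*}<1$. We use only indices $i\leq i_*+2$, so that $i\lesssim L$ and $K_i\lessapprox v^{-1/d}$. Let $\mathcal S$ be the union of the cubes
\[ C_l=[l\Delta,(l+1)\Delta]\times(\zeta+[0,\Delta]^{d-1}),\qquad0\leq l\leq1/\Delta. \]

Let $\mathcal N$ be the set of primitive $\nu$, taken up to sign, such that $g_J(\nu)\leq G_0$ for some $J\in\mathcal S$. If $J\in\mathcal S$ and $g_J(\nu)\leq G\leq G_0$, then $|\nu(J_1,\zeta)|\lesssim G\Delta$. As $G_0^d\Delta\to0$, (\ref{bad}) shows that the coefficient $\nu_1$ of $J_1$ is non-zero. Defining $s_\nu$ by $\nu(s_\nu,\zeta)=0$, we get
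\begin{equation}\label{zone}
|J_1-s_\nu|\lesssim G\Delta\lessapprox K_0^{-3/4}.
\end{equation}
For distinct $\nu,\tilde\nu\in\mathcal N$, the vector $\tilde\nu_1\nu-\nu_1\tilde\nu$ is non-zero and has no $J_1$ component. Applying (\ref{bad}) to it gives
\begin{equation}\label{apart}
|s_\nu-s_{\tilde\nu}|\gtrsim G_0^{-2d}\gtrapprox K_0^{-1/2}.
\end{equation}

The \emph{staircase} from $a$ to $b$ is the path which changes the coordinates of $a$ into those of $b$ one at a time, starting with the first.

\begin{lemma}\label{path}
There are points $a_l$ in the interior of $C_l$ such that the path $\Gamma$ made of the staircases from $a_l$ to $a_{l+1}$ has the following properties.
\begin{itemize}
\item[(a)] If $J\in\Gamma$ and $g(J)>G_i$, then $J$ is $K_i$-separated.
\item[(b)] At every vertex of $\Gamma$ one has $g>G_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $l$, put $D=C_l\cup C_{l+1}$ and fix $J_D\in D$. Choose $a\in C_l$ and $b\in C_{l+1}$ independently and uniformly. We first show that the staircase from $a$ to $b$ satisfies (a) and (b) with probability $1-O(1/L)$.

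By (\ref{zone}) and (\ref{apart}), at most one $\nu\in\mathcal N$ matters in $D$. Each vertex is uniformly distributed in a cube of side $\Delta$, so (b) fails with probability $O(vG_0/\Delta)=O(1/L)$.

For (a), let $Q_0=1/(K_0v)$. Let $\mathcal R$ be the set of $(q,p)\in\Z\times\Z^d$ such that $1\leq q\leq Q_0$ and $|qJ-p|<1/K_0$ for some $J\in D$. If $d\geq2$, (\ref{bad}) gives $q^{-1/(d-1)}\lesssim K_0^{-1}+q\Delta$ on $\mathcal R$, hence $q\gtrsim\Delta^{1/d-1}$. The last bound is trivial for $d=1$. It follows that
\begin{equation}\label{rad}
1/(qK_0)\lesssim\Delta/L^4,\qquad|p-qJ_D|\lesssim q\Delta.
\end{equation}
We now use the classical simplex argument of Davenport and Schmidt. The determinant of $d+1$ elements of $\mathcal R$ is an integer of size $\lesssim Q_0^{d+1}\Delta^d\lessapprox K_0^{-1/2}$, so it vanishes. Hence $\mathcal R\subset\nu^\perp$ for some primitive $\nu\in\Z^{d+1}$.

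Call a ball $B(p/q,1/(qK_i))$ \emph{forbidden} if $(q,p)\in\mathcal R$ and $q\leq|\nu|K_i^{d-1}/L^2$. Split $\mathcal R$ into $O(L)$ sets $\mathcal R_Q=\{Q/2<q\leq Q\}$, with $Q$ dyadic. Each segment of the staircase is parallel to an axis, and its $d-1$ other coordinates are uniformly distributed in a cube of side $\Delta$.

If $\mathcal R_Q$ does not span $\nu^\perp$, the points $p/q$ lie in an affine subspace of codimension at least two. By (\ref{rad}), the staircase meets one of the corresponding balls with probability $O(L^{-4})$.

If $\mathcal R_Q$ spans $\nu^\perp$, apply (G1) and (G2) to the lattice $\nu^\perp\cap\Z^{d+1}$, of covolume $|\nu|$, and to the section by $\nu^\perp$ of $\{|q|\leq Q,\ |p-qJ_D|\leq CQ\Delta\}$. This gives $\#\mathcal R_Q\lesssim Q(Q\Delta)^{d-1}/|\nu|$. A ball of index $i$ is met with probability $\lesssim(QK_i\Delta)^{1-d}$. So one of these balls is met with probability $\lesssim Q/(|\nu|K_i^{d-1})$. The sum over $Q\leq2|\nu|K_i^{d-1}/L^2$ is $O(L^{-2})$, and the sum over $i$ is then $O(1/L)$.

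Suppose that the staircase avoids all forbidden balls, and that one of its points $J$ is not $K_i$-separated. There is $(q,p)\in\mathcal R$ with $q\leq1/(K_iv)$ and $|qJ-p|<1/K_i$, and necessarily $q>|\nu|K_i^{d-1}/L^2$. Since $\nu(p/q)=0$,
\[ |\nu|\leq\frac{L^2}{vK_i^d},\qquad|\nu(J)|\leq\frac{|\nu|}{qK_i}\leq\frac{L^2}{K_i^d}. \]
Thus $g(J)\leq G_i$, which proves (a) for this staircase.

Finally, let $A_l$ be the set of $a\in C_l$ for which at least two thirds of the $b\in C_{l+1}$ give a suitable staircase (for the last cube, take the whole cube). Its relative measure is $1-O(1/L)$. So any $a_l\in A_l$ can be joined to some $a_{l+1}\in A_{l+1}$, and we conclude by induction.
\end{proof}

For $\nu\in\mathcal N$ and $1\leq G\leq G_0$, let $Z(\nu,G)=\{J\in\Gamma:g_J(\nu)\leq G\}$. By (\ref{zone}), this set meets $O(G)$ segments of $\Gamma$. By (b), $\nu(J)$ is not constant on any of them, so its slope there is at least $1$ in absolute value. Hence
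\begin{equation}\label{length}
Z(\nu,G)\ \text{is a union of $O(G)$ intervals of length at most $2vG$.}
\end{equation}

\subsection{Waiting times}

Let $\mathcal E$ be the finite set consisting of $(1,\zeta)$ and of the coordinate vectors of $\R^d$ with both signs. Fix a smooth function $\beta$ on $\R\times\R^d$, supported in the ball of radius $1/8$, and a small $c_*>0$, with the following property. For each $e\in\mathcal E$ there is $\varphi_e$ such that
\[ \beta(x,\varphi)=-e\cdot\varphi\quad\text{on the ball of centre $(0,\varphi_e)$ and radius $4c_*$.} \]

Let $\Theta(J,K)$ be the least $T$ such that any $T$ consecutive multiples of $J$ are $c_*/K$-dense in $\T^d$. The bound on $\Theta$ in terms of resonances used below is the discrete form of the ergodization estimate of \cite{BBB03}.

\begin{lemma}\label{wait}
Let $j_*\leq v^{-C}$. For $0\leq j<j_*$, let $\bar J_j$ be $K^{(j)}$-separated, with $1\leq K^{(j)}\lessapprox v^{-1/d}$, and let $|J_j'-\bar J_j|\leq v/8$. Then there is $\xi$ with $|\xi|\leq v/8$ such that
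\[ \sum_j\Theta(J_j'+\xi,K^{(j)})\lessapprox j_*/v. \]
\end{lemma}

\begin{proof}
Choose $\xi$ uniformly in its ball. Fix $j$, drop it from the notation, and put $J=J'+\xi$.

Consider $\Z^{d+1}$ with the norm $g_{\bar J}$, whose unit ball has volume $\asymp v$. The dual norm is comparable to $v|q|+|p-q\bar J|$, which is at least $1/K$ on non-zero integer vectors. By (G3), $\ell_{d+1}\lesssim K$. By (G1) and (G2), for $\ell_1\leq t\lesssim K$, the number of $\nu$ with $g_{\bar J}(\nu)\leq t$ is
\[ \lesssim\frac t{\ell_1}\prod_{i\geq2}\frac K{\ell_i}\asymp tK^dv. \]
Summing dyadically,
\begin{equation}\label{sum}
\sum_{0<g_{\bar J}(\nu)\leq CK}\frac1{g_{\bar J}(\nu)}\lesssim LK^dv\lessapprox1.
\end{equation}

Let $T\geq1/v$ and suppose $\Theta>T$. Apply (G3) to the lattice of the points $(q,qJ-p)$, with the norm $|q|/T+K|qJ-p|$. We find $\nu\neq0$ with $|\nu'|\lesssim K$ and $|\nu(J)|\lesssim1/T$. In particular $g_{\bar J}(\nu)\lesssim K$.

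For a given $\nu$ and $z>0$, the event $|\nu(J)|\leq z$ has probability $\lesssim z/(vg_{\bar J}(\nu))$. Indeed, if $|\nu(\bar J)|\geq v|\nu|/2$, then $|\nu(J)|\gtrsim vg_{\bar J}(\nu)$ for every $\xi$. Otherwise $g_{\bar J}(\nu)\lesssim|\nu'|$, and $\nu(J)$ has density $\lesssim1/(v|\nu'|)$. With (\ref{sum}) we obtain
\[ \mathbb P(\Theta>T)\lessapprox1/(vT). \]

Therefore, for a suitable $T_*\lessapprox j_*/v$, all the $j_*$ times are at most $T_*$ with probability at least $3/4$. The expectation of each $\min(\Theta,T_*)$ is $\lessapprox1/v$. Markov's inequality ends the proof.
\end{proof}

\subsection{The itinerary}

Until Section~\ref{last} we assume $k\geq k_n$, that is, $k-1\geq2d(4d^2+1)$. This implies
\begin{equation}\label{klarge}
K_0^{1-k}\leq v^8,\qquad v^{-2}K_0^{k-1}\leq v^{-\frac{k-1}d},\qquad\frac{k-1}d\geq d+6.
\end{equation}

Let $U$ be a smooth, even, $1$-periodic function, positive on $(0,1)$, equal to $x^2/2$ near $0$ and to $1/2$ on $[1/4,3/4]$. Put $P=i_*+3$ and
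\[ H_0=\tfrac12y^2-v^2U(Px)+\tfrac12|J|^2. \]
The pendulum has saddles at the points $a/P$, $a\in\Z$. We call $[i/P,(i+1)/P]$ \emph{cell $i$}, and denote its centre by $x_i$. On the separatrices the speed is exactly $v$ for $|x-x_i|\leq1/(4P)$.

Cell $i$ will carry bumps of width $1/K_i$. Put $\mu_i=v^2K_i^{1-k}$ and
\[ N_i=0\quad(i\leq2),\qquad N_i=\left\lfloor\frac1{vL^2G_{i-3}^3}\right\rfloor\quad(i\geq3),\qquad X_i=N_iv+\frac1{K_i}. \]
For $i\geq3$ we have $G_{i-3}\geq1$, $1\leq N_i\leq1/v$ and $G_{i-3}^3X_i\leq2/L^2$, because $G_0^3\lessapprox K_0^{3/4}$. In all cases $X_i\leq1/(8P)$. A passage through cell $i$ will consist of $2N_i+1$ kicks of size $\mu_i$.

For $J\in\Gamma$, let $i(J)\leq i_*$ be the least $i\geq0$ with $g(J)>G_i$. We say that cell $i$ is \emph{available} at $J$ if $i(J)\leq i\leq i(J)+2$. In that case $J$ is $K_i$-separated by Lemma~\ref{path}. If moreover $i\geq3$, then $J\in Z(\nu,G_{i-3})$ for some $\nu\in\mathcal N$.

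We define a sequence of passages. Start at the initial point $\bar J_0=J_0'$ of $\Gamma$, with the pendulum at the saddle of index $i(\bar J_0)+1$. Suppose that before passage $j$ the pendulum is at the saddle of index $a$, with
\begin{equation}\label{inv}
i(\bar J_j)\leq a\leq i(\bar J_j)+3.
\end{equation}
If $a\leq i(\bar J_j)+1$, it crosses cell $i_j=a$ to the right, and we set $\varsigma_j=1$. Otherwise it crosses cell $i_j=a-1$ to the left, and $\varsigma_j=-1$. In both cases the cell is available, and the new saddle has index $i(\bar J_j)+1$ or $i(\bar J_j)+2$.

Let $e_j\in\mathcal E$ be the direction of the current segment of $\Gamma$, and put
\[ J'_{j+1}=J'_j+(2N_{i_j}+1)\mu_{i_j}e_j. \]
Obtain $\bar J_{j+1}$ by advancing the same distance from $\bar J_j$, stopping at the end of the segment if it is reached. This distance is at most $3vK_0^{1-k}\leq v/2$. Since $g(J')\leq(1+|J-J'|/v)g(J)$, the index $i(\bar J_j)$ changes by at most one, and (\ref{inv}) persists. We continue to the end of $\Gamma$. There are $O(1/\Delta)$ segments, so by (\ref{klarge})
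\begin{equation}\label{err}
|J_j'-\bar J_j|\lesssim\Delta^{-1}vK_0^{1-k}\leq v^8.
\end{equation}

Let us count the passages. As $\Gamma$ has length $O(1)$, the cells $i\leq2$ are used $\lesssim v^{-2}K_0^{k-1}$ times. Let $i\geq3$ and $G=G_{i-3}$. There are $O(G^{d+1})$ non-empty sets $Z(\nu,G)$, and a complete step has length $\gtrapprox vG^{-3}K_i^{1-k}$. By (\ref{length}), cell $i$ is used $\lessapprox G^{d+6}K_i^{k-1}$ times. Since $K_i\lessapprox(vG)^{-1/d}$, (\ref{klarge}) shows that the total number of passages is
\begin{equation}\label{count}
j_*\lessapprox v^{-\frac{k-1}d}.
\end{equation}
We now fix $\xi$ by Lemma~\ref{wait}, with $K^{(j)}=K_{i_j}$, and put $J_j=J_j'+\xi$. These will be the actual values of $J$ between passages.

\subsection{The perturbation}\label{pert}

\paraga {\it The bumps.} Fix a cell $i$ and write $K,N,X,\mu$ for its parameters. Given $\varphi^0\in\T^d$, $J^0\in\R^d$ and a sign $\varsigma$, the corresponding \emph{tube} is the sequence
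\[ z_m=(x_i+\varsigma mv,\ \varphi^0+mJ^0),\qquad m\in\Z,\quad|m|\leq X/v. \]
If $J^0$ is within $v/4$ of a $K$-separated point, these points are at mutual distance at least $3/(4K)$. This is seen on the $x$ coordinate when $|m-m'|>1/(Kv)$, and on the $\varphi$ coordinate otherwise. The points with $|m|\leq N$ will carry a bump
\[ v^2K^{-k}\beta\big(K((x,\varphi)-z_m)\big). \]
To each passage $j$ through the cell we assign a tube with $\varsigma=\varsigma_j$ and
\begin{equation}\label{close}
|J_j-J^0|+(2N+1)\mu\leq c_*v/(KX).
\end{equation}

If $i\leq2$, the cell has a single bump, at $(x_i,0)$. We assign to passage $j$ the tube with $\varphi^0=0$ and $J^0=J_j$.

Let $i\geq3$, $G=G_{i-3}$ and $\nu\in\mathcal N$. Among the points of $Z(\nu,G)$ at which the cell is available, choose a $c_*v/(2KX)$-dense subset. By (\ref{length}), and since $KX\geq1$, it can be taken of cardinality $O(G^2KX)$. For each of its points $\bar J$ and each sign, we form a tube with $J^0=\bar J+\xi$. By (\ref{err}), each passage with $\bar J_j\in Z(\nu,G)$ has such a tube satisfying (\ref{close}).

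It remains to choose the phases $\varphi^0$ so that these tubes stay apart. Along a tube,
\[ \nu'\cdot\varphi\equiv\nu'\cdot\varphi^0+\sigma(x-x_i)\pmod1,\qquad\sigma=\varsigma\nu(J^0)/v,\qquad|\sigma|\leq2G. \]
Number the tubes $r=1,2,\dots$ by increasing slope $\sigma_r$. Choose $\varphi^0$ so that on tube $r$
\[ \nu'\cdot\varphi\equiv\psi_r(x):=\sigma_r(x-x_i+X)+4rG/K. \]
On $|x-x_i|\leq X$ we have $|\psi_r|\lesssim G^3X\to0$ and $\psi_{r+1}-\psi_r\geq4G/K$. If $r\neq r'$ and $|x-x'|\leq1/K$, it follows that $\|\psi_r(x)-\psi_{r'}(x')\|\geq2G/K$. As $|\nu'|\leq G$, points of different tubes are at distance at least $1/K$.

Fix a smooth function $\chi$, supported in $[-1/4,1/4]$ and equal to $1$ near $0$. Multiply the bumps attached to $\nu$ by $\chi(K_0^{2/3}(J_1-s_\nu))$. By (\ref{zone}) and (\ref{apart}), these cut-offs have disjoint supports for different $\nu$, and the one attached to $\nu$ equals $1$ within distance $v$ of $Z(\nu,G)$.

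Let $W_2$ be the sum of all the bumps in all the cells. Their supports are disjoint, so $|W_2|_{C^k}\lesssim v^2$.

\paraga {\it The orbit.} We first prescribe a motion, and then show that it is an orbit. It follows the flow of $H_0$, except for jumps of $y$ and $J$ at integer times. Passage $j$ is centred at an integer time $t_j$, at which $x=x_{i_j}$. At each of the times $t_j+m$, $|m|\leq N_{i_j}$, the action $J$ jumps by $\mu_{i_j}e_j$.

Put $t_{-1}=0$ and $\tau_0=\lceil L^2/v\rceil$, and choose $\varphi(0)$ arbitrarily. Suppose $t_{j-1}$ is chosen. Let $\varphi^f(t)$ be the free rotation with frequency $J_j$ which follows passage $j-1$ (or starts at time $0$ if $j=0$). With $\varphi^0$ the phase of the tube assigned to $j$, and $K=K_{i_j}$, choose $t_j$ such that
\begin{equation}\label{time}
\tau_0\leq t_j-t_{j-1}\leq\tau_0+\Theta(J_j,K),\qquad\|\varphi^f(t_j)-\varphi^0-\varphi_{e_j}/K\|\leq c_*/K.
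\end{equation}

Between $t_j$ and $t_{j+1}$ the pendulum has a constant energy $E_j$. We take it positive if $\varsigma_{j+1}=\varsigma_j$, so that the pendulum goes on to the next cell. We take it negative otherwise, so that it turns back into the same cell. For either sign, the travel time from centre to centre is continuous in $E$, tends to infinity as $E\to0$, and is $O(v^{-1}\log(v^2/|E|))$ for $0<|E|\leq v^3$. Fix a large constant $B$. At $|E|=v^B$ the travel time is less than $\tau_0$. By the intermediate value theorem we can choose $|E_j|\leq v^B$ so that it equals $t_{j+1}-t_j$. Before the first and after the last passage we use energy zero. At time $t_j$, the momentum $y$ then jumps by some $\delta_j=O(v^{B-1})$.

We claim that the jumps of $J$ are exactly those produced by the time-one map of $W_2$. Let $|m|\leq X/v$. By (\ref{close}) and (\ref{time}),
\[ \|\varphi(t_j+m)-\varphi^0-mJ^0-\varphi_{e_j}/K\|\leq2c_*/K. \]
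Also $|x(t_j+m)-x_{i_j}-\varsigma_jmv|\lesssim v^{B-2}$, which is less than $c_*/K$. So $(x,\varphi)$ is within $3c_*/K$ of $z_m+(0,\varphi_{e_j}/K)$, hence within $1/(8K)$ of $z_m$. By the separation of the tubes, it lies in no bump other than the one at $z_m$, if there is one.

For $|m|\leq N$, the function $W_2$ therefore equals $-\mu_{i_j}e_j\cdot\varphi$ plus a constant near the point. Its time-one map adds $\mu_{i_j}e_j$ to $J$ and changes nothing else. For $N<|m|\leq X/v$, $W_2$ vanishes near the point. At all remaining integer times, $|x-x_i|\geq X_i-c_*/K_i>N_iv+1/(8K_i)$ for every $i$, and $W_2$ vanishes near the point as well. This proves the claim.

To produce the jumps of $y$, let $\hat J_j$ be the value of $J$ just before time $t_j$, and let $\mu_*=\min_i\mu_i$. The points $\hat J_j$ are at mutual distance at least $\mu_*$. Indeed, the kicks between two of them either include one which increases $J_1$, and none decreases it, or they belong to a single staircase, along which every coordinate is monotone. Put
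\[ W_1=-\sum_j\delta_j\,(x-x_{i_j})\,\chi\!\left(\frac{x-x_{i_j}}v\right)\chi\!\left(\frac{|J-\hat J_j|}{\mu_*}\right). \]
The terms have disjoint supports, and $\mu_*$ is at least a fixed power of $v$. So $|W_1|_{C^k}\lesssim v^{B-1}\mu_*^{-k}\leq v^2$ if $B$ is large. At time $t_j$, the time-one map of $W_1$ adds $\delta_j$ to $y$ and changes nothing else. At the other integer times $|x-x_i|\geq v/2$ for all $i$, so it acts trivially.

The prescribed motion, taken just before the jumps at each integer time, is thus an orbit of the map $\Phi_1^{H_0}\circ\Phi_1^{W_2}\circ\Phi_1^{W_1}$.

\paraga {\it Suspension.} Take smooth functions $b_1,b_2\geq0$ of integral one, supported in $(0,1/2)$ and $(1/2,1)$ respectively. Put
\[ F(t,\cdot)=\big(b_1(t)W_1+b_2(t)W_2\big)\circ\Phi^{H_0}_{-t},\qquad0\leq t\leq1, \]
and extend $F$ periodically in $t$. The flow of $H_0+F$ is the flow of $H_0$ composed with that of $b_1W_1+b_2W_2$, so its time-one map is the map above. Since $v^2P^{k+1}\leq1$, the flow of $H_0$ is bounded in $C^k$ for $|t|\leq1$ and bounded actions. Hence
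\[ f=-v^2U(P\theta_1)+F(\theta_n,x,y,\varphi,J) \]
is smooth and satisfies $|f|_{C^k(\mathcal D_R)}\lesssim v^2P^k=o(\eps)$. We have $h+f=H_0+F+I_n$.

Start with $\theta_n=I_n=0$. Conservation of energy keeps $|I_n|\leq1+o(1)$, so the solution starts in $\mathcal D_{R/2}$ and stays in $\mathcal D_R$. Its action $J_1$ increases by $1-o(1)$. By (\ref{time}), Lemma~\ref{wait} and (\ref{count}), this takes a time
\[ \lessapprox j_*/v\lessapprox v^{-1-\frac{k-1}d}\lessapprox\eps^{-\frac12-\frac{k-1}{2(n-2)}}. \]
This proves Theorem~\ref{inst}(i).

\subsection{Smaller radii}\label{last}

For part (ii), let $k\geq3$ and $K=C(\rho/v)^{1/d}$ with $C$ large. Since $\rho^{d+1}\geq v$, we have $K\rho\geq C$.

We claim that $J=s(1,\zeta)$ is $K$-separated for every $s\in[\rho,3\rho]$. Suppose that $|qJ-p|<1/K$ with $1\leq q\leq1/(Kv)$. As $qs\geq C/K$, the first coordinate of $p$ satisfies
\[ 1\leq p_1\leq2qs\leq6\rho/(Kv)=6C^{-d}K^{d-1}. \]
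This is impossible for $d=1$. For $d\geq2$ we also have $\|p_1\zeta\|\leq2/K$, which contradicts (\ref{bad}).

We now repeat Section~\ref{pert} with a single cell ($P=1$), always crossed to the right, and a single bump of width $1/K$. Thus $N=0$, $X=1/K$ and $\mu=v^2K^{1-k}$. We take $e_j=(1,\zeta)$ and
\[ \bar J_j=J'_j=(\rho+j\mu)(1,\zeta),\qquad0\leq j\leq j_*=\lfloor2\rho/\mu\rfloor, \]
and choose $\xi$ by Lemma~\ref{wait}. Condition (\ref{close}) reduces to $\mu\leq c_*v$, and (\ref{klarge}) is not needed. The action $J_1$ increases by more than $\rho$ in a time
\[ \lessapprox j_*/v\lesssim\rho v^{-3}(\rho/v)^{\frac{k-1}d}\lessapprox\frac\rho{\eps^{3/2}}\left(\frac\rho{\sqrt\eps}\right)^{\frac{k-1}{n-2}}. \]
This completes the proof of Theorem~\ref{inst}. \qed

\end{document}
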